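\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\alb}{\mathsf{X}}
\newcommand{\xmo}{\alb^{-\omega}}
\newcommand{\nuke}{\mathcal{N}}
\newcommand{\lims}{\mathcal{J}_G}
\newcommand{\limg}{\mathcal{X}_G}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cdim}{ARdim}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Amenability of contracting groups at conformal dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

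\begin{document}

\begin{abstract}
Matte Bon, Nekrashevych and Zheng proved that a finitely generated contracting self-similar group is amenable if the Ahlfors-regular conformal dimension of its limit space is less than $2$. We determine what happens at $2$. If the conformal dimension equals $2$ and is attained, then the group is still amenable. In particular, the iterated monodromy group of every sub-hyperbolic rational function is amenable, even if the Julia set is the whole sphere. Without attainment the conclusion fails: we give an explicit non-amenable contracting group whose limit space has conformal dimension exactly $2$. This answers in the negative the question whether all contracting groups are amenable.
\end{abstract}

\maketitle

\section{Introduction}

Pansu's conformal dimension \cite{Pan} records how small the Hausdorff dimension of a metric space can be made by a quasisymmetric change of metric. It is an infimum, and whether the infimum is attained can matter as much as its value, as in the work of Bonk and Kleiner on Cannon's conjecture \cite{BK}. We show that attainment also matters for amenability.

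The spaces that we consider are limit spaces of contracting self-similar groups \cite{Nek05}. These groups include the iterated monodromy groups of expanding coverings and of sub-hyperbolic rational functions. In the latter case the limit space is the Julia set. Contracting groups have no non-abelian free subgroups \cite{Nek10}, and it has long been asked whether they are all amenable.

Positive answers were first obtained by random walk methods, for the Basilica group \cite{BV} and for automata of bounded and linear activity \cite{BKN,AAV}. Further cases came from extensive amenability \cite{JNS}. The most general criterion so far is due to Matte Bon, Nekrashevych and Zheng \cite[Theorem 1.1]{MNZ}. It says that if the limit space of a finitely generated contracting group has Ahlfors-regular conformal dimension $\alpha<2$, then the group is amenable, and its symmetric random walks with a finite moment of order greater than $\alpha$ are Liouville. Nekrashevych has since developed tools for checking this hypothesis \cite{Nek26a,Nek26b}.

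Our first result extends the amenability criterion to the endpoint.

\begin{thm}\label{t:amenable}
Let $G$ be a finitely generated contracting self-similar group. Suppose that its limit space has an Ahlfors-regular quasi-conformal metric of dimension at most $2$. Equivalently, its Ahlfors-regular conformal dimension is less than $2$, or is equal to $2$ and attained. Then $G$ is amenable.
\end{thm}

This removes the assumption, made in \cite[Corollary 1.2]{MNZ}, that the Julia set is a proper subset of the sphere.

\begin{cor}\label{c:rational}
The iterated monodromy group of every sub-hyperbolic complex rational function, and in particular of every post-critically finite one, is amenable.
\end{cor}

\subsection*{Sharpness of the bound}
Let $A$ be the alternating group of $\alb=\{1,\dots,9\}$. For $a\in A$, define automorphisms $a_0,a_1,a_2,a_3$ of the tree $\alb^*$ by $a_0(xw)=a(x)w$ and
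\begin{equation}\label{e:recursion}
\begin{aligned}
a_1&=(a_0,a_0,a_1,a_1,1,1,1,1,1),\\
a_2&=(1,1,1,1,a_0,a_1,a_2,1,1),\\
a_3&=(1,1,1,1,1,1,1,a_2,a_3).
\end{aligned}
\end{equation}
Let $\Gcal$ be the group generated by all these automorphisms.

\begin{thm}\label{t:example}
The group $\Gcal$ is contracting and non-amenable. The Ahlfors-regular conformal dimension of its limit space is equal to $2$.
\end{thm}

Thus attainment cannot be dropped from Theorem \ref{t:amenable}. A non-amenable group carries no non-degenerate Liouville random walk, so both conclusions of \cite[Theorem 1.1]{MNZ} fail for $\alpha=2$. We know of no earlier example of a non-amenable contracting group. By \cite{Nek10}, $\Gcal$ is a non-amenable group without non-abelian free subgroups that is generated by a finite automaton. A small modification also settles the question for unbranched coverings.

\begin{cor}\label{c:covering}
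There is a locally expanding self-covering of a compact metric space whose iterated monodromy group is not amenable.
\end{cor}

\subsection*{Further background and comparison with previous work}
The argument of \cite{MNZ} needs the limit space to have topological dimension one, and needs certain capacities on the Schreier graphs to tend to zero. Neither holds when the Julia set is the sphere. Our proof of Theorem \ref{t:amenable} uses only bounded energy, and does not involve entropy. It works with equivariant maps to unit spheres of Hilbert spaces, in the spirit of \cite{BCG}, and with the classical exponential (Fock space) construction \cite{Gui}.

The recursion \eqref{e:recursion} is modelled on the groups of P.~Neumann \cite{Neu} and the mother groups of \cite{BKN,AAV}. A chain of generators, each having the previous one as a section, was used by Amir and Vir\'ag \cite{AV} to get positive speed in non-contracting groups. Renormalization of random walks and Schur complements are established tools for proving amenability and computing spectra \cite{BV,Kai,GN}. We use them to bound a spectral gap from below, uniformly along the standard sequence of covers of a contracting group (see \cite{BGH}).

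\subsection*{Outline of the proofs}
Let $u$ be an equivariant map from the limit $G$-space to the unit sphere of a tempered representation. Taking tensor products over the vertices of level $n$ gives new maps of this kind. In dimension $2$ this operation does not increase a suitable energy, but it need not decrease it. However, the maps converge to a Gaussian map, and a Gaussian map can always be improved. Adding a little noise in finitely many directions, and retracting the other directions, lowers the energy from $\Lambda$ to $\Lambda-c\Lambda^2$. So the infimum of the energy is zero, and $G$ is amenable.

For $\Gcal$, we give each of the four families of generators a weight, to be thought of as a conductance. Passing to the next level of the tree transforms the weights by the series and parallel laws. We show that the spectral gap follows this transformation, provided that three of the four weights give up one unit at each step. The generators $a_0,a_1$ alone are critical, which accounts for the conformal dimension. The generators $a_2,a_3$ make the other weights grow polynomially, which pays for the units given up.

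\subsection*{On the Liouville property}
Theorem \ref{t:amenable} extends only the amenability statement of \cite{MNZ}. We do not know whether finitely supported symmetric random walks must be Liouville when the conformal dimension is equal to $2$ and attained.

\subsection*{Organisation of the article}
Section \ref{s:groups} recalls limit spaces. Section \ref{s:dimension} recalls their conformal dimension and derives two consequences of the hypothesis of Theorem \ref{t:amenable}. That theorem is proved in Section \ref{s:amenable}, and Theorem \ref{t:example} in Section \ref{s:example}. Section \ref{s:applications} proves the two corollaries.

\section{Self-similar groups and their limit spaces}\label{s:groups}

We refer to \cite{Nek05} and \cite[\S2]{MNZ} for the facts recalled here.

\subsection{Basic definitions}
Let $\alb$ be a finite alphabet with at least two letters, and let $\alb^*$ be the tree of finite words. The \emph{section} $g|_v$ of an automorphism $g$ of $\alb^*$ is defined by $g(vw)=g(v)g|_v(w)$. We have $(gh)|_v=g|_{h(v)}h|_v$. If $g$ fixes every letter, we write $g=(g|_x)_{x\in\alb}$.

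A group $G$ of automorphisms of $\alb^*$ is \emph{self-similar} if it is closed under taking sections. In particular, our self-similar groups act faithfully. Such a group is \emph{contracting} if there is a finite set $\nuke\subset G$ such that, for each $g\in G$, we have $g|_v\in\nuke$ for all long enough $v$. The smallest such set is the \emph{nucleus}. It is closed under taking sections.

\subsection{Contracting groups and limit space}
Let $G$ be contracting. The \emph{limit $G$-space} $\limg$ is the quotient of $\xmo\times G$ in which $\ldots x_2x_1\cdot g$ and $\ldots y_2y_1\cdot h$ are identified if for every $n$ there is $g_n\in\nuke$ with
\[g_n(x_n\ldots x_1)=y_n\ldots y_1,\qquad g_n|_{x_n\ldots x_1}\,g=h.\]
It is locally compact and metrizable, and $G$ acts on it from the right, properly and cocompactly. The \emph{limit space} is $\lims=\limg/G$, and $\pi\colon\limg\to\lims$ denotes the projection. The image $\Tcal_v\subset\lims$ of $\xmo v\cdot1$ is a \emph{tile} of level $|v|$. Two tiles $\Tcal_v,\Tcal_w$ of the same level meet if and only if $w=s(v)$ for some $s\in\nuke$.

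For $v\in\alb^*$, the formula $(\mathbf x\cdot g)\otimes v=\mathbf x\,g(v)\cdot g|_v$ defines a continuous map $\xi\mapsto\xi\otimes v$ of $\limg$ to itself. These maps satisfy
\begin{equation}\label{e:equivariance}
(\xi\otimes v)\otimes w=\xi\otimes vw,\qquad (\xi g)\otimes v=(\xi\otimes g(v))\,g|_v.
\end{equation}

\begin{lem}\label{l:shrink}
Let $U\subset\limg\times\limg$ be a $G$-invariant neighbourhood of the diagonal, and let $\xi,\zeta\in\limg$. Then $(\xi\otimes v,\zeta\otimes v)\in U$ for all long enough words $v$.
\end{lem}

\begin{proof}
Write $\xi=\mathbf x\cdot g$ and $\zeta=\mathbf y\cdot fg$. Up to translation, the pair in question is represented by $(\mathbf xw\cdot1,\ \mathbf yf(w)\cdot f|_w)$, where $w=g(v)$. Sections of $f$ at long words lie in $\nuke$. Hence these representatives stay in a compact set, and each of their accumulation points as $|w|\to\infty$ is a pair of equivalent sequences.
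\end{proof}

\section{Conformal dimension of contracting groups}\label{s:dimension}

\subsection{Visual metric and conformal dimension}
We follow \cite[\S3]{MNZ}. For $z,z'\in\lims$, let $\ell(z,z')$ be the largest $n$ such that $z$ and $z'$ lie in intersecting tiles of level $n$. For small $\alpha>0$ there is a \emph{visual metric} $d_\alpha\asymp e^{-\alpha\ell}$ on $\lims$. A $d_\alpha$-ball of radius $e^{-\alpha n}$ meets a uniformly bounded number of tiles of level $n$.

A metric $d$ on $\lims$ is \emph{quasi-conformal} if it is quasisymmetric to $d_\alpha$. This means that there is a homeomorphism $\Theta$ of $[0,\infty)$ such that
\[\frac{d(z,z')}{d(z,y)}\le\Theta\left(\frac{d_\alpha(z,z')}{d_\alpha(z,y)}\right)\qquad\text{for all }z,z'\text{ and }y\ne z.\]
It is \emph{Ahlfors-regular of dimension $Q$} if there is a measure $\nu$ with $\nu(B_d(z,r))\asymp r^Q$ for $r$ up to the diameter. The infimum of the dimensions of Ahlfors-regular quasi-conformal metrics is the \emph{Ahlfors-regular conformal dimension} $\cdim\lims$.

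To bound it from above we use Nekrashevych's version of a theorem of Carrasco Piaggio \cite{Car}. Let $\Gamma_n$ be the directed graph on $\alb^n$ with an edge $(v,s)$ from $v$ to $s(v)$, labelled $s|_v$, for every $s\in\nuke$. A directed path is \emph{essential} if the product of its labels is not in $\nuke$. For $p\ge1$, let $M_p(n)$ be the infimum of $\sum_e\rho(e)^p$ over all functions $\rho\ge0$ on the edges whose sum along every essential path is at least $1$.

\begin{thm}[{\cite[Theorem 1.3]{Nek26a}}]\label{t:modulus}
We have $\cdim\lims=\inf\{p:\theta_p<1\}$, where $\theta_p=\lim_nM_p(n)^{1/(np)}$.
\end{thm}

\subsection{Metrics of dimension at most two}\label{ss:energy}
From here to the end of Section \ref{s:amenable}, $G$ satisfies the hypothesis of Theorem \ref{t:amenable}, and $d$ is a metric as in that theorem.

By a \emph{kernel} we mean a function $K\colon\limg\times\limg\to[0,\infty)$ invariant under the diagonal action of $G$. By \eqref{e:equivariance}, the operator $\Lcal K(\xi,\zeta)=\sum_{x\in\alb}K(\xi\otimes x,\zeta\otimes x)$ maps kernels to kernels, and
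\[\Lcal^nK(\xi,\zeta)=\sum_{v\in\alb^n}K(\xi\otimes v,\zeta\otimes v).\]
Put
\[q(\xi,\zeta)=d(\pi\xi,\pi\zeta)^2,\qquad q_\infty=\limsup_{n\to\infty}\Lcal^nq.\]
The bound on the dimension of $d$ is used only in the next lemma.

\begin{lem}\label{l:bounded}
The function $q_\infty$ is finite. For every $\xi$, we have $q_\infty(\xi,\zeta)\to0$ as $\zeta\to\xi$.
\end{lem}

\begin{proof}
Let $\xi=\mathbf x\cdot g$. For $v\in\alb^n$ put $z_v=\pi(\xi\otimes v)\in\Tcal_{g(v)}$ and $z'_v=\pi(\zeta\otimes v)$. Suppose that $j\in\mathbb Z$ is such that
\begin{equation}\label{e:close}
\ell(z_v,z_v')\ge n+j\quad\text{for all large $n$ and all $v\in\alb^n$.}
\end{equation}
Let $B_v$ be the $d_\alpha$-ball of radius $e^{-\alpha n}$ around $z_v$, and let $r_v=d(z_v,\lims\setminus B_v)$. Below, $C$ denotes constants depending only on $G$ and the two metrics.

Quasisymmetry gives $d(z_v,z'_v)\le\Theta(Ce^{-\alpha j})\,r_v$. The open $d$-ball of radius $r_v$ around $z_v$ lies in $B_v$, and $Q\le2$, so $r_v^2\le C\nu(B_v)$. The balls $B_v$ have bounded overlap, because $v\mapsto g(v)$ is a bijection of $\alb^n$. Hence $\sum_vr_v^2\le C$, and
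\[q_\infty(\xi,\zeta)\le C\,\Theta(Ce^{-\alpha j})^2.\]

If $\zeta=\mathbf y\cdot fg$ and the sections of $f$ at level $n_0$ lie in $\nuke$, then \eqref{e:close} holds with $j=-n_0$. This proves finiteness.

Now fix $j\ge0$. The images of the sets $\xmo w\cdot h$, for $w\in\alb^j$ and $h\in G$, form a locally finite cover of $\limg$ by compact sets. So if $\zeta$ is close enough to $\xi$, then both points lie in one of these sets. In that case $z_v,z'_v\in\Tcal_{wh(v)}$, and \eqref{e:close} holds. Since $j$ is arbitrary, the second claim follows.
\end{proof}

\begin{defn}
The \emph{energy} $[K]\in[0,\infty]$ of a kernel $K$ is the least $\Lambda\geq0$ such that $\limsup_n\Lcal^nK\le\Lambda q_\infty$ pointwise, or $\infty$ if there is no such $\Lambda$.
\end{defn}

The energy is subadditive and positively homogeneous, and $[q]\le1$. By Lemma \ref{l:shrink}, if $K\le K'$ on an invariant neighbourhood of the diagonal, then $[K]\le[K']$.

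\begin{lem}\label{l:partition}
There are a continuous function $\chi\colon\limg\to[0,1]$, a relatively compact set $O\subset\limg$, an invariant neighbourhood $U$ of the diagonal and a constant $L\ge1$ with the following properties. The functions $\chi_g(\xi)=\chi(\xi g^{-1})$ satisfy $\sum_{g\in G}\chi_g=1$, and for $(\xi,\zeta)\in U$:
\begin{enumerate}
\item $\sum_g|\chi_g(\xi)-\chi_g(\zeta)|\le L\,q(\xi,\zeta)^{1/2}$;
\item if $\chi_g(\xi)+\chi_g(\zeta)>0$, then $\xi,\zeta\in Og$.
\end{enumerate}
\end{lem}

\begin{proof}
The action is proper and cocompact. So there are finitely many relatively compact open sets $O_i$ and finite subgroups $H_i$ such that $O_ig=O_i$ for $g\in H_i$, $O_ig\cap O_i=\varnothing$ for $g\notin H_i$, and the sets $\pi(O_i)$ cover $\lims$. Take a $d$-Lipschitz partition of unity $(\psi_i)$ with $\supp\psi_i\subset\pi(O_i)$. The sets $S_i=O_i\cap\pi^{-1}(\supp\psi_i)$ are compact. Put
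\[\chi=\sum_i|H_i|^{-1}\,\mathbf 1_{O_i}\cdot(\psi_i\circ\pi),\qquad O=\bigcup_iO_i.\]
Then $\chi$ is continuous and $\sum_g\chi_g=1$.

Let $U$ be the set of pairs such that, for all $i$ and $g$, if one of the two points lies in $S_ig$ then both lie in $O_ig$. It is invariant and contains the diagonal. It is open because the translates of $S_i$ form a locally finite family. Property (2) holds by definition. On $U$, the sum in (1) is at most $\sum_i|\psi_i(\pi\xi)-\psi_i(\pi\zeta)|$.
\end{proof}

\section{Tempered maps and amenability}\label{s:amenable}

\subsection{Preliminaries}
Hilbert spaces in this section are real, and $G$ acts on them from the right. An orthogonal representation is \emph{tempered} if its complexification is weakly contained in the regular representation. We use the following standard facts \cite[Appendices F and G]{BHV}.
\begin{itemize}
\item Temperedness passes to restrictions to subgroups and to outer tensor products. It can be checked on a subgroup of finite index.
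\item A pointwise limit of diagonal coefficients of unit vectors in tempered representations is again such a coefficient. The group is amenable if and only if the constant function $1$ is one.
\item A representation is tempered if its tempered subrepresentations span a dense subspace.
\end{itemize}

If $\Hcal$ is tempered, then so is $\Hcal^{\otimes\alb^n}$ with the action
\begin{equation}\label{e:tensor}
\Big(\bigotimes_vy_v\Big)g=\bigotimes_v\big(y_{g(v)}\,g|_v\big).
\end{equation}
Indeed, the stabilizer of level $n$ has finite index in $G$, and it embeds in $G^{\alb^n}$ because the action on the tree is faithful.

\begin{defn}
A \emph{tempered map} is a continuous equivariant map $u$ from $\limg$ to the unit sphere of a tempered representation.
\end{defn}

For any equivariant map $u$ to a Hilbert space with an isometric action, let $K_u(\xi,\zeta)=\|u(\xi)-u(\zeta)\|^2$. Put
\[\Lambda_*=\inf\{[K_u]:u\text{ is a tempered map}\}.\]
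This number is finite. To see it, let $u(\xi)\in\ell^2(G)$ be the normalization of the vector $(\chi_g(\xi))_g$. That vector has a bounded number of non-zero entries, with sum $1$, so its norm is bounded below. Lemma \ref{l:partition} then gives $K_u\le Cq$ on $U$.

\subsection{The Gaussian limit}
For a Hilbert space $E$, let $\Fcal(E)$ be the Hilbert space generated by unit vectors $e(a)$, $a\in E$, with
\[\langle e(a),e(a')\rangle=\exp(-\|a-a'\|^2/2).\]
An affine isometric action on $E$ gives an orthogonal representation $e(a)g=e(ag)$ on $\Fcal(E)$.

\begin{prop}\label{p:gauss}
Let $u$ be a tempered map with $[K_u]=\Lambda<\infty$. Then there are an affine isometric action of $G$ on a Hilbert space $E$ and a continuous equivariant map $b\colon\limg\to E$ such that $K_b\le\Lambda q_\infty$, $[K_b]\le\Lambda$, and $\Fcal(E)$ is tempered.
\end{prop}

\begin{proof}
Let $K$ be the pointwise limit of $\Lcal^nK_u$ along a non-principal ultrafilter. For every $j\geq0$, the kernel $\Lcal^jK$ is the limit of $\Lcal^{n+j}K_u$, so $\Lcal^jK\le\Lambda q_\infty$. The kernel $K$ is invariant and conditionally of negative type. Hence $K=K_b$ for an equivariant map $b$ whose image has dense affine span in $E$ \cite[\S C.2]{BHV}. The map $b$ is continuous by Lemma \ref{l:bounded}.

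It remains to show that $\Fcal(E)$ is tempered. Consider a finite combination $a=\sum_it_ib(\xi_i)$ with $\sum_it_i=1$, and an element $g\in G$. For $v\in\alb^n$ put
\[y_v=\sum_it_iu(\xi_i\otimes v),\qquad y_v'=\sum_it_iu(\xi_ig\otimes v)=y_{g(v)}\,g|_v.\]
Let $\eps_v$ be the maximum of $K_u(\zeta\otimes v,\zeta'\otimes v)$ as $\zeta,\zeta'$ range over the points $\xi_i$ and $\xi_ig$. As $n\to\infty$, the sums $\sum_v\eps_v$ stay bounded because $\Lambda<\infty$. Also $\max_v\eps_v\to0$, by Lemma \ref{l:shrink} and the continuity of $u$.

The norms of $y_v$ and $y_v'$ are $1+O(\eps_v)$, and $\|y_v-y'_v\|^2=O(\eps_v)$. Therefore
\[\frac{\langle y_v,y'_v\rangle}{\|y_v\|\,\|y_v'\|}=1-\tfrac12\|y_v-y_v'\|^2+O(\eps_v^2).\]
The sum $\sum_v\|y_v-y_v'\|^2$ is a fixed linear combination of values of $\Lcal^nK_u$. The same combination of values of $K_b$ is $\|a-ag\|^2$. Consequently the unit vectors $w_n=\bigotimes_vy_v/\|y_v\|$ in the tempered representations \eqref{e:tensor} satisfy
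\[\langle w_n,w_ng\rangle\longrightarrow\exp(-\|a-ag\|^2/2)=\langle e(a),e(a)g\rangle\]
along the ultrafilter. So $e(a)$ generates a tempered subrepresentation. Such points $a$ are dense in $E$, and $e$ is continuous, so these subrepresentations span a dense subspace of $\Fcal(E)$.
\end{proof}

\subsection{Lowering the energy}

\begin{prop}\label{p:gain}
There is a constant $C$ with the following property. For every tempered map $u$ of finite energy and every $\eps\in(0,1/2]$, there is a tempered map $u'$ with
\[[K_{u'}]\le(1-\eps/8)[K_u]+C\eps^2.\]
\end{prop}

\begin{proof}
Take $\chi,O,U,L$ from Lemma \ref{l:partition}. By Lemma \ref{l:bounded} and compactness, there is a finite set $Z\subset\limg$ such that $\min_{\zeta\in Z}q_\infty(\zeta,\xi)\le1/(32L^2)$ for every $\xi\in O$. This set does not depend on $u$.

Let $\Lambda=[K_u]$, and take $b$ and $E$ from Proposition \ref{p:gauss}. Let $\pr_g$ be the orthogonal projection of $E$ onto the affine span of $b(Zg)$. Its linear part $P_g$ has rank at most $|Z|$. The vector $n_g(\xi)=b(\xi)-\pr_g(b(\xi))$ satisfies
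\begin{equation}\label{e:normal}
\|n_g(\xi)\|^2\le\frac{\Lambda}{32L^2}\qquad\text{for }\xi\in Og.
\end{equation}
Define
\[b'(\xi)=b(\xi)-\eps\sum_g\chi_g(\xi)n_g(\xi),\qquad R_\xi=\sum_g\chi_g(\xi)P_g.\]
The operator $R_\xi$ has finite rank, and $0\le R_\xi\le1$. Let $\mathbf z_\xi$ be a centred Gaussian vector in $E$ with covariance $\eps R_\xi$, and put
\[u'(\xi)=\det(1+2\eps R_\xi)^{1/4}\;\mathbb E\big[e(b'(\xi)+\mathbf z_\xi)\big]\in\Fcal(E).\]
This map is equivariant.

Fix $\xi$ and $\zeta$, and write
\[\Delta=b'(\xi)-b'(\zeta),\qquad S=1+\eps(R_\xi+R_\zeta),\qquad Y=\eps S^{-1/2}(R_\xi-R_\zeta)S^{-1/2}.\]
For independent $\mathbf z_\xi$ and $\mathbf z_\zeta$, the Gaussian integral gives
\[\mathbb E\exp\big(-\|\Delta+\mathbf z_\xi-\mathbf z_\zeta\|^2/2\big)=(\det S)^{-1/2}\exp\big(-\langle S^{-1}\Delta,\Delta\rangle/2\big).\]
We have $1+2\eps R_\xi=S^{1/2}(1+Y)S^{1/2}$ and $1+2\eps R_\zeta=S^{1/2}(1-Y)S^{1/2}$. It follows that
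\[\langle u'(\xi),u'(\zeta)\rangle=\det(1-Y^2)^{1/4}\exp\big(-\langle S^{-1}\Delta,\Delta\rangle/2\big).\]
This formula shows that $u'$ is continuous and takes values in the unit sphere, so it is a tempered map. Since $2-2t\le-2\log t$ and $\|Y\|\le1/2$, it also gives
\begin{equation}\label{e:twoterms}
K_{u'}(\xi,\zeta)\le\langle S^{-1}\Delta,\Delta\rangle+\|Y\|_{\mathrm{HS}}^2.
\end{equation}

Now suppose that $(\xi,\zeta)\in U$. By Lemma \ref{l:partition}(1),
\[\|Y\|_{\mathrm{HS}}^2\le\eps^2\|R_\xi-R_\zeta\|_{\mathrm{HS}}^2\le\eps^2|Z|L^2q(\xi,\zeta).\]
For the other term, let $\beta=b(\xi)-b(\zeta)$. Since $n_g(\xi)-n_g(\zeta)=(1-P_g)\beta$, we have
\[\Delta=(1-\eps+\eps R_\xi)\beta-\eps r,\qquad r=\sum_g\big(\chi_g(\xi)-\chi_g(\zeta)\big)n_g(\zeta).\]
Lemma \ref{l:partition} and \eqref{e:normal} give $\|r\|^2\le\Lambda q(\xi,\zeta)/32$.

The function $t\mapsto(1-\eps+\eps t)/\sqrt{1+\eps t}$ is positive and increasing on $[0,1]$. So it is at most $(1+\eps)^{-1/2}\le1-\eps/4$ there. Using $S^{-1}\le(1+\eps R_\xi)^{-1}$ and then the convexity of the square, we get
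\[\langle S^{-1}\Delta,\Delta\rangle\le\big((1-\eps/4)\|\beta\|+\eps\|r\|\big)^2\le(1-\eps/4)\|\beta\|^2+4\eps\|r\|^2.\]
Substituting in \eqref{e:twoterms},
\[K_{u'}\le(1-\eps/4)K_b+\big(\eps\Lambda/8+\eps^2|Z|L^2\big)q\qquad\text{on }U.\]
Since $[K_b]\le\Lambda$ and $[q]\le1$, the proposition holds with $C=|Z|L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{t:amenable}}
Proposition \ref{p:gain} gives $\Lambda_*\le(1-\eps/8)\Lambda_*+C\eps^2$ for all small $\eps$. As $\Lambda_*$ is finite, it is zero.

Fix $\xi\in\limg$. By Proposition \ref{p:gauss}, for every $\Lambda>0$ there is a unit vector $w=e(b(\xi))$ in a tempered representation such that
\[1\ge\langle w,wg\rangle\ge\exp\big(-\Lambda q_\infty(\xi,\xi g)/2\big)\qquad\text{for all }g\in G.\]
These coefficients tend pointwise to $1$ as $\Lambda\to0$. Hence $G$ is amenable.\qed

\section{A non-amenable contracting group}\label{s:example}

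\subsection{Contraction and approximating groups}
We return to the group $\Gcal$ defined by \eqref{e:recursion}. For each $j$, the map $a\mapsto a_j$ is an injective homomorphism, whose image we call $A_j$. Each letter $x$ is used by exactly one group $A_{o(x)}$ with $o(x)\in\{1,2,3\}$, and $a_{o(x)}|_x=a_{t(x)}$, where
\[\begin{array}{c|ccccccccc}
x&1&2&3&4&5&6&7&8&9\\\hline
o(x)&1&1&1&1&2&2&2&3&3\\
t(x)&0&0&1&1&0&1&2&2&3
\end{array}\]
The sets $\alb_i=o^{-1}(i)$ are disjoint, so $A_1,A_2,A_3$ commute. Hence $\Gcal$ is a quotient of
\[F=A_0*B,\qquad B=A_1\times A_2\times A_3.\]
The group $F$ is non-amenable. The defining formulas give a homomorphism $F\to F\wr A=F^\alb\rtimes A$, so elements of $F$ have sections in $F$.

Let $l$ denote word length with respect to $A_0\cup B$, in $F$ or in $\Gcal$, and put $\nuke=A_0\cup A_1\cup A_2\cup A_3$. Elements of $A_0$ have trivial sections at letters, and elements of $B$ have their sections at letters in $\nuke$. Since a shortest word alternates between $A_0$ and $B$,
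\begin{equation}\label{e:halving}
l(g|_x)\le\lceil l(g)/2\rceil\qquad(x\in\alb).
\end{equation}
So all deep enough sections of a given element lie in $\nuke$, and $\Gcal$ is contracting. Every element of $\nuke$ is a section at a letter of an element of $\nuke$, so $\nuke$ is the nucleus.

Let $N_n$ be the normal subgroup of elements of $F$ that fix $\alb^n$ pointwise and have trivial sections, in $F$, at level $n$. Put $\Gcal_n=F/N_n$. Then $\Gcal_0=F$, and $\Gcal_{n+1}$ embeds in $\Gcal_n\wr A$. The subgroups $N_n$ increase. Their union is the kernel of $F\to\Gcal$, because non-trivial elements of $\nuke$ act non-trivially on the tree.

\subsection{Renormalization of the spectral gap}
In any unitary representation of $F$, the operator
\[D_j=1-\frac1{|A|}\sum_{a\in A}a_j\]
is the orthogonal projection onto the complement of the $A_j$-invariant vectors. For a quotient $H$ of $F$ and $w\in[0,\infty)^4$, let $\lambda(H,w)$ be the bottom of the spectrum of $\sum_{j=0}^3w_jD_j$ on $\ell^2(H)$. It is non-decreasing in each $w_j$. If all $w_j$ are positive, then $\lambda(H,w)=0$ if and only if $H$ is amenable, by Kesten's criterion.

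\begin{prop}\label{p:descent}
There is an absolute constant $c_0>0$ with the following property. Let $\kappa\ge\beta\ge\gamma>0$, put $\varphi(t)=\kappa t/(\kappa+t)$, and suppose that $\varphi(\gamma)\ge1$. Let
\begin{align*}
w&=(\kappa+1,\ \kappa,\ \beta,\ \gamma),\\
w'&=\big(\kappa+\varphi(\beta)-1,\ \ \kappa+\varphi(\beta)-1,\ \ \varphi(\beta)+\varphi(\gamma)-1,\ \ \varphi(\gamma)\big).
\end{align*}
Then $\lambda(\Gcal_{n+1},w)\ge\min\{c_0,\lambda(\Gcal_n,w')\}$ for every $n\ge0$.
\end{prop}

\begin{proof}
We work in $\ell^2(\Gcal_n\wr A)$. As a representation of any subgroup, this space is a multiple of the regular one. This applies to $\Gcal_{n+1}$, whose projections we denote by $D_j$. It also applies to the copy of $\Gcal_n$ in the coordinate $y\in\alb$, whose projections we denote by $D_{j,y}$. Projections belonging to different coordinates commute.

For an operator $T$, write $\overline T$ for the average of $\sigma T\sigma^{-1}$ over $\sigma\in A_0$. Put
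\[(k_1,k_2,k_3)=(\kappa,\beta,\gamma),\qquad T=\sum_{i=1}^3k_iD_i,\qquad M=\overline{\varphi(T)}.\]

\smallskip\noindent\emph{Step 1: the series law.}
Write $f=f_0+f_1$, where $f_1=D_0f$. For $t\geq0$ and any vectors $g_0,g_1$ we have $\kappa\|g_1\|^2+t\|g_0+g_1\|^2\ge\varphi(t)\|g_0\|^2$. Applying this in each eigenspace of $T$ gives
\[\Big\langle\sum_jw_jD_jf,f\Big\rangle=(\kappa+1)\|f_1\|^2+\langle Tf,f\rangle\ge\|f_1\|^2+\langle\varphi(T)f_0,f_0\rangle.\]
The last term equals $\langle Mf_0,f_0\rangle$, since $f_0$ is $A_0$-invariant. It therefore suffices to prove that $M\ge\min\{c_0,\lambda(\Gcal_n,w')\}$ for some absolute constant $c_0\in(0,1]$.

\smallskip\noindent\emph{Step 2: main term and error.}
For $x\in\alb$ put $E_x=D_{t(x),x}$ and $c_x=\varphi(k_{o(x)})$, so that $c_1\ge\dots\ge c_9$. Define
\[V=\sum_xc_xE_x-\varphi(T).\]
Consider the finite group that is the product, over $x$, of the images of $A_{t(x)}$ in the coordinate $x$. It contains the images of $A_1,A_2,A_3$, and the $E_x$ are central in its group algebra. So the $E_x$ and $D_1,D_2,D_3$ all commute.

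For $Z\subset\alb$, consider the subspace on which $E_x=1$ for $x\in Z$ and $E_x=0$ for $x\notin Z$. On this subspace $D_i=0$ if $Z\cap\alb_i$ is empty. If $Z\cap\alb_i$ is a single letter $x$, then $A_i$ acts only through the coordinate $x$, so $D_i=1$. The function $\varphi$ is increasing and subadditive. Hence $0\le V\le\sum_{x\in Z}c_x$ on this subspace, and we have three cases.
\begin{itemize}
\item If $|Z|\le1$, then $V=0$.
\item If $Z=\{y,9\}$ with $y\ne9$, then $V\le2c_9$. This is clear for $y=8$. For $y<8$ it holds because $\varphi(T)\ge c_y$.
\item Otherwise, let $x$ be the smallest letter of $Z$. Then $V\le9c_x$, and $Z$ contains a letter $y\notin\{x,9\}$.
\end{itemize}
In all cases,
\begin{equation}\label{e:error}
0\le V\le9\sum_{x}\ \sum_{y\notin\{x,9\}}c_xE_xE_y.
\end{equation}
The exclusion of $y=9$ matters: it will keep the last weight free of error.

Averaging over $A_0$ gives $M=M_0-\overline V$, where
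\[M_0=\frac19\sum_{y}h_y,\qquad h_y=\sum_xc_xD_{t(x),y}.\]
Since $\varphi(\kappa)=\kappa/2$, the table shows that $h_y=\sum_jw_j'D_{j,y}+D_{0,y}+D_{1,y}+D_{2,y}$. Thus
\begin{equation}\label{e:main}
M_0-R\ge\lambda(\Gcal_n,w'),\qquad\text{where }R=\frac19\sum_y(D_{0,y}+D_{1,y}+D_{2,y}).
\end{equation}
Note also that $0\le\overline V\le M_0$, since $M\ge0$.

\smallskip\noindent\emph{Step 3: a rough bound.}
We claim that $M\ge cM_0$ for an absolute constant $c>0$.

Fix $x$ and let $i=o(x)$. Since $|\alb_i|\le4$ and $|\alb|=9$, there is $\sigma\in A_0$ that fixes $x$ and satisfies $\sigma(\alb_i)\cap\alb_i=\{x\}$. For $a,b\in A$, the commutator $[a_i,\sigma b_i\sigma^{-1}]$ equals $[a,b]_{t(x)}$ in the coordinate $x$, and is trivial in the other coordinates. The group $A$ is perfect and transitive on $\alb$. Hence every element of the copy of $A_{t(x)}$ in any coordinate $y$ is a product of elements of $A_0$-conjugates of $A_i$. The number of factors is bounded by an absolute constant.

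Each factor $s$ satisfies $\|sf-f\|^2\le4|A|\langle\overline{D_i}f,f\rangle$. So $D_{t(x),y}\le C\,\overline{D_i}$ for an absolute constant $C$. On the other hand $\varphi(T)\ge c_xD_i$, so $c_x\overline{D_i}\le M$. Summing over $x$ gives $h_y\le9CM$ for every $y$, which proves the claim.

\smallskip\noindent\emph{Step 4: low and high energies.}
Let $\delta=\big(243(1+2/c)\big)^{-1}$. The operators $h_y$ commute. Let $\Pi$ be the product of their spectral projections for the interval $[0,\delta]$. It commutes with $M_0$. Take vectors $f=\Pi f$ and $f'=(1-\Pi)f'$. Then $\langle M_0f',f'\rangle\ge\delta\|f'\|^2/9$.

For $y\ne y'$ the projection $D_{j,y'}$ commutes with $h_y$. Therefore, for every $x$,
\[c_x\|D_{t(x),y}D_{j,y'}f\|^2\le\langle h_yD_{j,y'}f,D_{j,y'}f\rangle\le\delta\|D_{j,y'}f\|^2.\]
Apply this to each term of each $A_0$-conjugate of \eqref{e:error}. A letter $y\ne9$ has $t(y)\le2$, and $t$ takes each value at most three times. We obtain
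\begin{equation}\label{e:low}
\langle\overline Vf,f\rangle\le81\delta\sum_{y\neq9}\langle\overline{E_y}f,f\rangle\le243\,\delta\,\langle Rf,f\rangle.
\end{equation}
Since $0\le\overline V\le M_0$, the Cauchy--Schwarz inequality gives
\[2|\langle\overline Vf,f'\rangle|\le\frac2c\langle\overline Vf,f\rangle+\frac c2\langle M_0f',f'\rangle.\]
We now use $\langle M_0f,f'\rangle=0$ and Step 3, followed by \eqref{e:low} and \eqref{e:main}:
\begin{align*}
\langle M(f+f'),f+f'\rangle&\ge\langle M_0f,f\rangle-\Big(1+\frac2c\Big)\langle\overline Vf,f\rangle+\frac c2\langle M_0f',f'\rangle\\
&\ge\langle(M_0-R)f,f\rangle+\frac{c\delta}{18}\|f'\|^2\\
&\ge\lambda(\Gcal_n,w')\|f\|^2+\frac{c\delta}{18}\|f'\|^2.
\end{align*}
The proposition follows with $c_0=\min\{1,c\delta/18\}$.
\end{proof}

\subsection{Proof of non-amenability}\label{ss:nonamenable}
For $m\ge27$, define
\[w^{(m)}=(m^2+1,\ m^2,\ 3m,\ \gamma_m),\qquad\frac1{\gamma_m}=\frac1{13}-\sum_{k\ge m}\frac1{k^2}.\]
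Then $13<\gamma_m<26$. Apply Proposition \ref{p:descent} with $(\kappa,\beta,\gamma)=(m^2,3m,\gamma_m)$. Since $1/\varphi(t)=1/t+1/m^2$, we have $\varphi(\gamma_m)=\gamma_{m+1}>13$. Also $\varphi(3m)\ge3m-9$. Hence
\[w_0'=w_1'\ge m^2+3m-10\ge(m+1)^2+1,\qquad w'_2\ge3m+3,\qquad w'_3=\gamma_{m+1}.\]
That is, $w'\ge w^{(m+1)}$ in each coordinate, and so
\[\lambda(\Gcal_{n+1},w^{(m)})\ge\min\{c_0,\lambda(\Gcal_n,w^{(m+1)})\}.\]
All entries of every $w^{(m)}$ are at least $1$. By induction, for every $n$,
\begin{equation}\label{e:uniform}
\lambda(\Gcal_n,w^{(27)})\ge\lambda_*:=\min\{c_0,\lambda(F,(1,1,1,1))\}>0.
\end{equation}

Suppose that $\Gcal$ is amenable. Then some finitely supported unit vector $f\in\ell^2(\Gcal)$ satisfies $\sum_jw^{(27)}_j\langle D_jf,f\rangle<\lambda_*$. Lift the elements of its support to $F$. The left-hand side depends only on the values of $f$ and on which of the finitely many equations $a_jg=h$ between these elements hold. For large $n$, the same equations hold in $\Gcal_n$ as in $\Gcal$. So $f$ can be transported to $\Gcal_n$, contradicting \eqref{e:uniform}. Thus $\Gcal$ is not amenable.

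\subsection{The conformal dimension}
Non-amenability and Theorem \ref{t:amenable} imply that $\cdim\mathcal J_\Gcal\ge2$, and that the value $2$ is not attained. The next proposition therefore completes the proof of Theorem \ref{t:example}.

\begin{prop}
We have $\cdim\mathcal J_\Gcal\le2$.
\end{prop}

\begin{proof}
Fix $p>2$. By Theorem \ref{t:modulus}, it suffices to show that $M_p(n)$ decays exponentially.

Let $\Gcal$ act on $\Omega_n=\alb^n\times\Gcal$ by $h\cdot(v,g)=(h(v),h|_vg)$. Then $\Omega_{n+1}=\alb\times\Omega_n$, with $h\cdot(x,z)=(h(x),h|_x\cdot z)$. For a finitely supported function $f\colon\Omega_n\to[0,1]$, let $P_jf$ be the $A_j$-invariant function closest to $f$ in $\ell^p$. On each $A_j$-orbit, its value lies between the minimum and the maximum of $f$. Put $\Ecal_j(f)=\|f-P_jf\|_p^p$.

Given $\tau_1,\tau_2,\tau_3\in(0,1)$, define a function on $\Omega_{n+1}$ by
\[\tilde f(x,z)=(1-\tau_{o(x)})f(z)+\tau_{o(x)}P_{t(x)}f(z).\]
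The function $(x,z)\mapsto f(z)$ is $A_0$-invariant. For $i\ge1$, the function equal to $P_{t(x)}f(z)$ when $x\in\alb_i$, and to $\tilde f(x,z)$ otherwise, is $A_i$-invariant. Comparing $\tilde f$ with these functions gives
\[\Ecal_0(\tilde f)\le\sum_x\tau_{o(x)}^p\Ecal_{t(x)}(f),\qquad\Ecal_i(\tilde f)\le(1-\tau_i)^p\sum_{x\in\alb_i}\Ecal_{t(x)}(f).\]
Let $\Ecal=\sum_j\mu_j\Ecal_j$, where $\mu_0=\mu_1=1$ and $\mu_2,\mu_3>0$. With $r_i=\tau_i^p+\mu_i(1-\tau_i)^p$, we get
\[\Ecal(\tilde f)\le(2r_1+r_2)\big(\Ecal_0(f)+\Ecal_1(f)\big)+(r_2+r_3)\Ecal_2(f)+r_3\Ecal_3(f).\]

We now choose the parameters. Take $\tau_1=1/2$, so that $2r_1=2^{2-p}<1$. Take $\mu_2<1-2r_1$, and then $\tau_2$ so small that $r_2<\mu_2$. This is possible because $r_2$ equals $\mu_2$ and has negative derivative at $\tau_2=0$. In the same way, take $\mu_3<\mu_2-r_2$, and then $\tau_3$ with $r_3<\mu_3$. With these choices there is $\theta<1$, independent of $n$ and $f$, such that $\Ecal(\tilde f)\le\theta\,\Ecal(f)$.

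Let $f_0$ be the indicator function of $\{g:l(g)\le3\}\subset\Omega_0$, and let $f_{n+1}=\tilde f_n$. Then $\Ecal(f_n)\le\theta^n\Ecal(f_0)$. The value $f_{n+1}(h\cdot(x,z))$ is a convex combination of the values $f_n(s\,h|_x\cdot z)$ with $s\in\nuke$. If $l(h)\le3$, then $l(s\,h|_x)\le3$ by \eqref{e:halving}. By induction, $f_n(v,g)$ is a convex combination of values $f_0(hg)$ with $l(h)\le3$. In particular,
\[f_n(v,1)=1,\qquad f_n(v,g)=0\quad\text{if }l(g)>6.\]

For $v\in\alb^n$, $v'\in\alb^4$ and $s\in\nuke$, give the edge $(vv',s)$ of $\Gamma_{n+4}$ the weight
\[\rho(vv',s)=\sup_{g\in\Gcal}\big|f_n(v,g)-f_n(s\cdot(v,g))\big|.\]
Consider an essential path that starts at $vv'$ and applies $s_1,\dots,s_k$. Put $h=s_k\cdots s_1$, so that $h|_{vv'}\notin\nuke$. By \eqref{e:halving}, elements of length at most $6$ have all their sections at level $4$ in $\nuke$. Hence $l(h|_v)>6$. So the sum of $\rho$ along the path is at least $|f_n(v,1)-f_n(h(v),h|_v)|=1$.

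Finally, $\|f_n-f_n\circ s\|_p^p\le2^p\Ecal_j(f_n)$ for $s\in A_j$. Therefore
\[M_p(n+4)\le\sum_e\rho(e)^p\le9^4\sum_{s\in\nuke}\|f_n-f_n\circ s\|_p^p\le C\theta^n.\qedhere\]
\end{proof}

\section{Examples}\label{s:applications}

\subsection{Iterated monodromy groups of rational functions}

\begin{proof}[Proof of Corollary \ref{c:rational}]
If the Julia set of $f$ is not the whole sphere, the statement is \cite[Corollary 1.2]{MNZ}. Otherwise $f$ has no attracting cycle. Being sub-hyperbolic, it is then post-critically finite. Its iterated monodromy group is therefore finitely generated and contracting, and the limit space is the Julia set \cite[Theorem 6.4.4]{Nek05}.

By results of Ha\"issinsky and Pilgrim \cite{HP09,HP11}, this identification is a quasisymmetry between a visual metric and the spherical metric; see \cite[\S6.2]{MNZ}. The spherical metric is Ahlfors-regular of dimension $2$, so Theorem \ref{t:amenable} applies.
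\end{proof}

One function that is now covered is $f(z)=1-2/z^4$. Its critical points are $0$ and $\infty$, and $0\mapsto\infty\mapsto1\mapsto-1\mapsto-1$. So it is post-critically finite with no periodic critical point, and its Julia set is the sphere.

\subsection{An expanding covering with non-amenable iterated monodromy group}
A self-similar group is \emph{regular} if, whenever an element fixes an infinite word, its section at some prefix of that word is trivial. Every regular contracting group is the iterated monodromy group of a locally expanding self-covering of a compact metric space; see \cite[Proposition 4.5.23]{Nek22} and \cite[\S2]{Nek26a}.

\begin{proof}[Proof of Corollary \ref{c:covering}]
Keep the notation of Section \ref{s:example}, and let $g\mapsto\bar g$ be the retraction $F\to B$ that kills $A_0$. Let $F$ act on words over the alphabet $\alb\times B$ by the recursion
\[g(x,b)=(g(x),\bar gb),\qquad g|_{(x,b)}=g|_x.\]
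Let $\widehat\Gcal$ be the resulting group of tree automorphisms. The sections are the same as before, so $\widehat\Gcal$ is contracting. The projection $(\alb\times B)^*\to\alb^*$ is equivariant and surjective. Hence $\widehat\Gcal$ maps onto $\Gcal$, and it is not amenable.

Suppose that $g\in F$ fixes an infinite word. Its sections along that word eventually lie in $\nuke$, and each of them fixes the next letter. Non-trivial elements of $A_1,A_2,A_3$ fix no letter of $\alb\times B$, and elements of $A_0$ have trivial sections at letters. So the sections are eventually trivial, and $\widehat\Gcal$ is regular.
\end{proof}

\end{document}
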